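\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

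\title[Generic automorphism groups on basic loci]{Generic automorphism groups on basic affine Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the generic automorphism group on every irreducible component of a basic affine Deligne--Lusztig variety $X_\mu(b)$, for any unramified $p$-adic group and any cocharacter $\mu$. We only exclude $p=2$ in types $B,C,F$ and $p\leq 3$ in type $G_2$. Up to an explicit central term, the group is a Moy--Prasad subgroup whose depth is governed by the distance from a general point to the building of $J_b$. We show that the largest such distance is the Schremmer--Viehmann depth of $\mu$, and we compute all of them for minuscule $\mu$. Oort's conjecture on supersingular abelian varieties thus becomes a special case of a numerical criterion for all reductive groups.
\end{abstract}

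\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ with residue field $\Fq$ and ramification index $e$. Let $\breve F$ be the completion of its maximal unramified extension, with Frobenius $\sigma_0$. Let $G$ be an unramified reductive group over $F$, let $K\subset G(\breve F)$ be a $\sigma_0$-stable hyperspecial subgroup, and let $\varpi\in F$ be a uniformizer. For a dominant cocharacter $\mu$ and a basic $b\in G(\breve F)$ we consider the affine Deligne--Lusztig variety
$$X=X_\mu(b)=\{gK\mid g^{-1}b\sigma_0(g)\in K\varpi^\mu K\},$$
which we assume to be non-empty. It parametrizes crystals with $G$-structure in a fixed isogeny class. The group $J=J_b(F)$ of self-quasi-isogenies acts on $X$, and the stabilizer of a point is the automorphism group of the corresponding crystal. For minuscule $\mu$, these varieties uniformize the basic loci of Shimura varieties.

Oort \cite[Problem 4]{EMO} conjectured that a generic supersingular principally polarized abelian variety of dimension $g\geq2$ has no automorphisms besides $\pm1$. By uniformization, this leads to the question of which torsion elements lie in the generic stabilizer for $G=\mathrm{GSp}_{2g}$. The following is known.

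\begin{itemize}
\item Viehmann \cite{V} proves Oort's conjecture, with the necessary exceptions $p=2$, $g\leq4$. Her paper also describes the many earlier partial results. Karemaker and Yu \cite{KY} give a second proof for odd $p$.
\item For $g=3$, Karemaker, Yobuko and Yu \cite{KYY} obtain a mass formula, and hence the volume of the entire stabilizer.
\item For $p\geq5$, Shimada and Takamatsu \cite{ST} prove the analogous statement on several smaller strata, and for certain strata for $\mathrm{GL}_{2g}$ and $\mathrm{GSO}_{4m}$.
\item Philippe, Schnelle and Viehmann \cite{PSV} compute the entire generic stabilizer for $G=\mathrm{GL}_n$ and minuscule $\mu$. They observe that their version of Oort's conjecture holds whenever the depth of $\mu$ in the sense of \cite{SV} is at least $2$.
\end{itemize}

Each of these results concerns a particular split classical group and a minuscule cocharacter. Our aim is to compute the entire generic stabilizer for arbitrary $G$ and $\mu$. By Remark \ref{remadj} we may assume, and do so from now on, that $G$ is adjoint and $F$-simple and that $\mu\neq0$.

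The points of $X$ are vertices of the Bruhat--Tits building $\cB$ of $G(\breve F)$, which contains the building of $J$. Let $Z$ be an irreducible component of $X$. By \cite{HZZ}, its stabilizer is the parahoric subgroup $J_{y,0}$ of a vertex $y=y(Z)$ of the building of $J$. Let $\xi(Z)$ be the dominant rational coweight giving the position of a general point of $Z$ relative to $y$. We call
$$d(Z)=\max_{\alpha}\,\la\alpha,\xi(Z)\ra$$
the \emph{radius} of $Z$, where $\alpha$ runs through the roots of $G$.

Let $J_{y,r}$ and $J_{y,r+}$ be the Moy--Prasad subgroups, for the valuation with $v(\varpi)=1$. For $r<0$ both symbols mean $J_{y,0}$. Let $H$ be the reductive quotient at $y$ and let $\fz=(\Lie H)^H$. For a positive integer $r$ we identify $J_{y,r}/J_{y,r+}$ with $(\Lie H)(\Fq)$. We use the condition
\begin{equation}\tag{$*$}\label{star}
p>2\ \text{ if $G$ is of type $B$, $C$ or $F_4$},\qquad p>3\ \text{ if $G$ is of type $G_2$}.
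\end{equation}
There is no restriction in types $A$, $D$ and $E$.

\begin{thm}\label{thmmain}
Assume \eqref{star}. Let $Z$ be an irreducible component of $X$, with vertex $y$ and radius $d$. Then all points of a dense open subset of $Z$ have the same stabilizer $N(Z)$ in $J$. It satisfies $J_{y,(d-1)+}\subseteq N(Z)\subseteq J_{y,d-1}$, and
$$N(Z)/J_{y,(d-1)+}=\begin{cases}
1&\text{if }d\notin\Z,\\
\mathrm{Cent}(H)(\Fq)&\text{if }d=1,\\
\fz(\Fq)&\text{if }d\in\Z,\ d\geq2.
\end{cases}$$
\end{thm}

Our second result computes the radius. For a $\sigma_0$-orbit $\cO$ of simple roots let $\omega_\cO$ be the sum of the corresponding fundamental weights. Following Schremmer and Viehmann \cite{SV}, put
$$\depth(G,\mu)=\max_\cO\,\la\omega_\cO,\mu\ra .$$

\begin{thm}\label{thmradius}
Let $p$ be arbitrary.
\begin{enumerate}
\item Every component $Z$ satisfies $\frac12\max_\alpha\la\alpha,\mu\ra\leq d(Z)\leq\depth(G,\mu)$.
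\item The upper bound is attained by some component. If $G$ is split and $\mu$ is minuscule, it is attained by all components.
\item Let $\mu$ be minuscule. Then the radii of the components are exactly the numbers $\max_{i,\cO}\la\tau^i\omega_\cO,\lambda\ra$, where $\tau$ is a twisted Coxeter element and $\lambda$ is a $\tau$-balanced Weyl conjugate of $\mu$ in the sense of Definition \ref{defbal}.
\item Let $G$ be split and $b=1$. Then the $J$-orbits of components can be indexed by the elements $\mathbf b$ of weight zero in the crystal of highest weight $\mu$ in such a way that $d(Z_{\mathbf b})=\sum_i m_i\varepsilon_i(\mathbf b)$. Here $\sum_i m_i\alpha_i$ is the highest root of $G$.
\end{enumerate}
\end{thm}

For split $G$ and minuscule $\mu$, the radius is therefore as follows.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccc}
G,\mu&A_{n-1},\omega_r^\vee&B_n&C_g&D_n,\omega_1^\vee&D_n,\omega_n^\vee&E_6&E_7\\ \hline
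d&\frac{r(n-r)}{n}&1&\frac g2&1&\frac{n-2}{2}&2&3
\end{array}$$
In the first case, Theorem \ref{thmmain} is the formula of \cite{PSV}. The additional summand that sometimes occurs in their formula is $\fz$. Outside the situations of (3) and (4), we know the largest radius but only bounds for the others.

\begin{cor}\label{coroort}
Assume \eqref{star}. If $d(Z)>1+\frac{e}{p-1}$, or if equality holds and $d(Z)\notin\Z$, then $N(Z)$ is torsion free.
\end{cor}

For $F=\Q_p$, this applies to all components as soon as $\la\alpha,\mu\ra\geq5$ for some root $\alpha$. In the Siegel case with $p$ odd and $g\geq3$, we find that the evident automorphisms of the generic polarized $p$-divisible group noted in \cite[Section 3]{V} are the only ones (Corollary \ref{corsiegel}). The Siegel case with $p=2$ violates \eqref{star}. There our method still determines $N(Z)$ up to one step of the filtration, which is enough to recover Viehmann's theorem for $g\geq5$.

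The proofs in \cite{V} and \cite{PSV} use coordinates on the locus of cyclic Dieudonn\'e modules. Such coordinates are not available in general, and we work in the building instead. Viewing $X$ as a subset of a bounded neighbourhood of the building of $J$ goes back to Rapoport and Zink \cite{RZ2} and to Cornut and Nicole \cite{CN}. In Section \ref{secref} we show that $y(Z)$ is the point of the building of $J$ closest to a general $x\in Z$.

In Section \ref{secrad} we look from this closest point at the geodesic joining $x$ to its Frobenius image. The resulting path in the dominant chamber has to touch a wall in each Frobenius orbit of walls. Unfolding the path produces a twisted Coxeter element, and Theorem \ref{thmradius} follows from its action on the roots.

In Section \ref{secproof} we prove Theorem \ref{thmmain}. The geometry of $Z$ forces a single root coordinate to vanish on $N(Z)$ in depth $d-1$. Since $N(Z)$ is normal in $J_{y,0}$, this one condition determines the group. Section \ref{secoort} contains the applications to Oort's conjecture.

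\section{Reformulation in the building}\label{secref}

\begin{rem}\label{remadj}
For general $G$, the map from $X$ to the corresponding variety for $G_{\rm ad}$ is an isomorphism on connected components. The latter variety is a product over the simple factors. An element of $J$ fixes a point if and only if it lies in the kernel of the Kottwitz map and fixes the image of that point. This justifies the assumptions made in the introduction.
\end{rem}

Let $k=\overline{\mathbb F}_q$. Varieties are perfect schemes over $k$, identified with their $k$-valued points. Let $\Phi$ be the root system of $G$, let $W$ be its Weyl group and let $V$ be the real span of the coweights. A scalar product on $V$ invariant under $W$ and $\sigma_0$ gives a CAT(0) metric on $\cB$. For $x,x'\in\cB$ let $\inv(x,x')\in V$ be the dominant representative of $x'-x$, computed in any apartment containing both points. We choose signs so that $\varpi^\lambda$ acts on the standard apartment as translation by $\lambda$.

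Put $\sigma=b\sigma_0$. It acts on $\cB$ and, by conjugation, on $G(\breve F)$. We have $J=G(\breve F)^\sigma$, the building of $J$ is the convex subset $\cB^\sigma$, and $\inv(\sigma x,\sigma x')=\sigma_0\inv(x,x')$. As $G$ is adjoint, $G(\breve F)/K$ is the set of hyperspecial vertices, and $X$ consists of those $x$ with $\inv(x,\sigma x)=\mu$.

Call an orbit $\cO$ \emph{fractional} if $\la\omega_\cO,\mu\ra\notin\Z$, and let $\ell$ be the number of fractional orbits. We use two known results. First, $X$ is locally perfectly of finite type \cite{HV} and equidimensional \cite{Ta}, and by \cite{Ha1,Ha2,Zhu}
\begin{equation}\label{eqdim}
\dim X=\sum_\cO\lfloor\la\omega_\cO,\mu\ra\rfloor=\la\rho,\mu\ra-\ell/2 .
\end{equation}
The second equality holds because $\omega_\cO-w_0\omega_\cO$ lies in the root lattice. Second, the stabilizer $J_{y(Z),0}$ of a component $Z$ is a very special parahoric subgroup \cite[Theorem A]{HZZ}. This means that its reductive quotient has the largest number of roots among all parahoric subgroups of $J$, see \cite[Proposition 2.2.5]{HZZ}.

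A component $Z$ is bounded. Thus each parahoric subgroup of $G(\breve F)$ has exactly one orbit meeting $Z$ in a dense open subset, and $\xi(Z)=\inv(y(Z),x)$ does not depend on the general point $x\in Z$.

\begin{lemma}\label{lemgen}
Let $N(Z)\subseteq J$ be the subgroup fixing $Z$ pointwise. Then $N(Z)$ is the stabilizer of every point of a dense open subset of $Z$.
\end{lemma}
\begin{proof}
A point lying on no other component has its stabilizer in $J_{y(Z),0}$. The group $J_{y(Z),0}/N(Z)$ is finite, and each of its non-trivial elements fixes a proper closed subset of $Z$.
\end{proof}

Let $y\in\cB^\sigma$ be any point. Let $P_r=G(\breve F)_{y,r}$ and $P=P_0$, so that $J_{y,r}=P_r^\sigma$. Let $x_0$ be a hyperspecial vertex and $Q$ its stabilizer in $P$. Put
$$\cL(g)=g^{-1}\sigma(g)\quad(g\in P),\qquad \Omega=\{h\in P\mid\inv(x_0,h\sigma x_0)=\mu\}.$$
Then $X\cap Px_0=\cL^{-1}(\Omega)x_0$. The groups $Q$ and $\sigma Q$ are connected, so every irreducible component $\Omega'$ of $\Omega$ satisfies $Q\,\Omega'\,\sigma Q=\Omega'$. The following use of the Lang map is standard, compare \cite[Section 4.4]{XZ}.

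\begin{lemma}\label{lemlang}
Let $\Omega'\subseteq\Omega$ be locally closed and irreducible with $Q\,\Omega'\,\sigma Q=\Omega'$. Then $J_{y,0}$ permutes the irreducible components of $\cL^{-1}(\Omega')x_0$ transitively, and their dimension is $\dim\Omega'\sigma x_0$. In this way the components of $\Omega$ correspond bijectively to the $J_{y,0}$-orbits of components of $X\cap Px_0$.
\end{lemma}
\begin{proof}
We may work in $P/P_n$ for large $n$. There $\cL$ is a finite \'etale Galois covering with group $J_{y,0}/J_{y,n}$, and $Q$ and $\sigma Q$ have the same dimension.
\end{proof}

Now let $y=y(Z)$, and let $C$ be the $P$-orbit that meets $Z$ in a dense subset. For $x_0\in C$, the image $\bar Q$ of $Q$ in $H=P/P_{0+}$ is a parabolic subgroup.

\begin{lemma}\label{lemrat}
Choose $x_0\in C$ such that $\bar Q$ contains a $\sigma$-stable Borel subgroup $B$ of $H$. Then the closure of the image of $\{g\in P\mid gx_0\in Z\}$ in $H$ contains $H(\Fq)$.
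\end{lemma}
\begin{proof}
The set $Z\cap C$ is a component of $X\cap C$ and is stable under $J_{y,0}$. So the set in question is $\cL^{-1}(\Omega')$ for a component $\Omega'$ of $\Omega$. The closure of the image of $\Omega'$ in $H$ is a closed union of $B$-double cosets, and therefore contains $1$. Since $\cL$ and $J_{y,0}\to H(\Fq)$ are surjective, the image of $\cL^{-1}(\Omega')$ is the full Lang preimage of the image of $\Omega'$. The Lang map of $H$ is open, so taking preimages commutes with taking closures.
\end{proof}

\begin{lemma}\label{lemnear}
For general $x\in Z$, the point of $\cB^\sigma$ closest to $x$ is $y(Z)$.
\end{lemma}
\begin{proof}
Let $D\subseteq\cB^\sigma$ be a closed ball around $y=y(Z)$. It meets finitely many facets. A dense open subset of $Z$ lies in a single orbit of each of the corresponding parahoric subgroups of $G(\breve F)$. Hence the function $\dist(\cdot,x)$ on $D$ is the same for all general $x\in Z$, and so it is invariant under $J_{y,0}$. It has a unique minimum on the convex set $D$, and $y$ is the only fixed point of $J_{y,0}$ in $\cB^\sigma$. So the minimum is at $y$, and by convexity it is a minimum on all of $\cB^\sigma$.
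\end{proof}

\section{The radius of an irreducible component}\label{secrad}

A \emph{twisted Coxeter element} is an automorphism $\tau=s_1\dotsm s_r\sigma_0$ of $V$, where $\cO_1,\dotsc,\cO_r$ are the $\sigma_0$-orbits of simple roots in some order and $s_i$ is the reflection in some $\alpha_i\in\cO_i$. Let $\Xi_\tau$ be the set of all weights $\tau^i\omega_\cO$. The next lemma is essentially classical, see \cite[VI, \S1.11]{Bou} and \cite[Section 7]{Sp}.

\begin{lemma}\label{lemcox}
The map $\tau-1$ is invertible, and $\chi\mapsto\alpha_\chi:=\tau^{-1}\chi-\chi$ is a bijection $\Xi_\tau\to\Phi$. Each $\tau$-orbit in $\Phi$ contains exactly one positive root that $\tau$ makes negative. If $\tau\xi-\xi=\lambda$, then
\begin{equation}\label{eqcox}
\la\alpha_\chi,\xi\ra=\la\chi,\lambda\ra\quad\text{for all }\chi\in\Xi_\tau .
\end{equation}
\end{lemma}
\begin{proof}
The positive roots made negative by $\tau$ are
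$$\beta_i=\sigma_0^{-1}s_r\dotsm s_{i+1}\alpha_i=\omega_{\cO_i}-\tau^{-1}\omega_{\cO_i}.$$
If $\tau v=v$, then $\la\beta_i,v\ra=0$ for all $i$. By descending induction, $\la\alpha_i,\sigma_0v\ra=0$ for all $i$. Thus $v=\sigma_0v$ is killed by all simple roots, and $v=0$. It follows that each $\tau$-orbit in $\Phi$ has sum zero, and so contains some $\beta_i$. Hence $\chi\mapsto\alpha_\chi$ is bijective. The $\beta_i$ lie in different orbits because $\tau^j\omega_\cO\in W\omega_\cO$. Formula \eqref{eqcox} is immediate.
\end{proof}

\subsection{The upper bound}
Let $x\in X$ be arbitrary and let $y$ be the point of $\cB^\sigma$ closest to $x$. Let $(x_t)_{0\leq t\leq1}$ be the geodesic from $x$ to $\sigma x$, and put $\pi(t)=\inv(y,x_t)$. We can cover $[0,1]$ by finitely many closed intervals on each of which $x_t$ stays in one closed Weyl chamber with apex $y$ in one apartment. So $\pi$ is piecewise linear with derivative in $W\mu$. Moreover $\pi(1)=\sigma_0\pi(0)$.

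\begin{lemma}\label{lemwall}
For every orbit $\cO$ there are $\alpha\in\cO$ and $t\in[0,1]$ with $\la\alpha,\pi(t)\ra=0$.
\end{lemma}
\begin{proof}
Suppose not. Let $\eta$ be a small positive multiple of the sum of the fundamental coweights belonging to $\cO$, so that $\pi(t)-\eta$ is dominant for all $t$. In a closed Weyl chamber with apex $y$ containing $x_t$, let $z_t$ be the point with $\inv(y,z_t)=\eta$. Every root takes on $z_t-y$ a value between $0$ and its value on $x_t-y$. So $z_t$ lies in every apartment containing $y$ and $x_t$. Since the stabilizer of $\pi(t)$ in $W$ fixes $\eta$, the point $z_t$ does not depend on the chosen chamber.

By construction $z_t$ is constant on each of the above intervals, so $z_0=z_1$. On the other hand $z_1=\sigma z_0$, because $\sigma y=y$ and $\sigma_0\eta=\eta$. Thus $z_0\in\cB^\sigma$. Dominant vectors have non-negative scalar product, so
$$\dist(z_0,x)=|\pi(0)-\eta|<|\pi(0)|=\dist(y,x),$$
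which contradicts the choice of $y$.
\end{proof}

\begin{prop}\label{propupper}
For every $x\in X$, with closest point $y\in\cB^\sigma$, and every root $\alpha$, we have $\la\alpha,\inv(y,x)\ra\leq\depth(G,\mu)$.
\end{prop}
\begin{proof}
For each orbit choose $\alpha_i$ and $t_i$ as in Lemma \ref{lemwall}, numbered so that $0=t_0\leq t_1\leq\dotsb\leq t_r\leq t_{r+1}=1$. Let $\tau=s_1\dotsm s_r\sigma_0$ be the resulting twisted Coxeter element. The path which equals $s_1\dotsm s_i\pi(t)$ on $[t_i,t_{i+1}]$ is continuous, and its derivative lies in $W\mu$. It runs from $\xi=\inv(y,x)$ to $\tau\xi$. Hence $\lambda=\tau\xi-\xi$ lies in the convex hull of $W\mu$. By Lemma \ref{lemcox}, $\la\alpha,\xi\ra=\la\chi,\lambda\ra$ for some $\cO$ and some $\chi\in W\omega_\cO$. This is at most $\la\omega_\cO,\mu\ra$.
\end{proof}

Together with Lemma \ref{lemnear}, this gives the upper bound in Theorem \ref{thmradius}(1). The lower bound follows by pairing the triangle inequality $\mu\leq\inv(x,y)+\inv(y,\sigma x)$ with the highest roots.

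\subsection{Components attached to Coxeter elements}

\begin{lemma}\label{lemcount}
Let $y\in\cB^\sigma$ and $x\in X$ be such that $y$, $x$ and $\sigma x$ lie in one apartment. Put $\xi=x-y$ and $\xi'=\sigma x-y$. Let $Q$ be the stabilizer of $x$ in $P=G(\breve F)_{y,0}$. Then $\dim Q\sigma x=\la\rho,\mu\ra-n/2$, where
$$n=\#\{\alpha\in\Phi\mid\la\alpha,\xi\ra\notin\Z,\ \la\alpha,\xi\ra>0>\la\alpha,\xi'\ra\}.$$
\end{lemma}
\begin{proof}
Affine roots take integral values at $x$ and $\sigma x$. There are $\la2\rho,\mu\ra$ affine roots $\psi$ with $\psi(x)\geq0>\psi(\sigma x)$, and we sort them by $\psi(y)$. Those with $\psi(y)\geq0$ number $A=\dim Q\sigma x$. Those with $-1<\psi(y)<0$ number $n$. Via $\psi\mapsto-1-\psi$, those with $\psi(y)\leq-1$ correspond to the affine roots with $\psi(y)\geq0$ and $\psi(\sigma x)\geq0>\psi(x)$. The number of these differs from $A$ by $\dim Px-\dim P\sigma x$, which is zero as $\sigma P=P$. Thus $2A+n=\la2\rho,\mu\ra$.
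\end{proof}

Let $\lambda\in W\mu$ and let $\cO$ be fractional. The sequence $\la\tau^i\omega_\cO,\lambda\ra$, read cyclically along the $\tau$-orbit of $\omega_\cO$, has no integral term and has sum zero. So it changes sign at least twice.

\begin{defn}\label{defbal}
We call $\lambda\in W\mu$ \emph{$\tau$-balanced} if for every fractional $\cO$ this cyclic sequence changes sign exactly twice.
\end{defn}

Let $\xi=(\tau-1)^{-1}\lambda$ and $\xi'=\tau\xi$. By \eqref{eqcox}, the number $n$ of Lemma \ref{lemcount} is half the total number of these sign changes. Thus $\lambda$ is $\tau$-balanced if and only if $n=\ell$.

That Coxeter elements lead to strata of maximal dimension is familiar from \cite{HNY}. We need the following more precise statement.

\begin{prop}\label{propcox}
Let $\tau$ be a twisted Coxeter element. Then $\mu$ is $\tau$-balanced. For every $\tau$-balanced $\lambda$ there is a component $Z$ such that $\xi(Z)$ is $W$-conjugate to $(\tau-1)^{-1}\lambda$. Its radius is $\max_{\chi\in\Xi_\tau}\la\chi,\lambda\ra$.
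\end{prop}
\begin{proof}
The successive differences of the sequence $\la\tau^{-i}\omega_\cO,\mu\ra$ are the $\la\alpha,\mu\ra$, where $\alpha$ runs through a $\tau$-orbit. By Lemma \ref{lemcox}, this orbit consists of one run of positive roots and one run of negative roots. As $\mu$ is dominant, the sequence rises once and falls once in each period. So $\mu$ is $\tau$-balanced.

Now let $\lambda$ be $\tau$-balanced, write $\tau=c\sigma_0$, and lift $c$ to $\dot c\in K$. Then $\varpi^\lambda\dot c\sigma_0$ acts on the standard apartment by $v\mapsto\lambda+\tau v$, and has a unique fixed point $y$ there. So $\varpi^\lambda\dot c$ is basic. It has the same Kottwitz invariant as $b$, and we may assume that it equals $b$. The origin $x_0$ lies in $X$, and $\xi=x_0-y$ satisfies $\tau\xi-\xi=\lambda$. The projection of $\cB$ onto the apartment commutes with $\sigma$ and does not increase distances. It maps $\cB^\sigma$ to $y$, so $y$ is the point of $\cB^\sigma$ closest to $x_0$.

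We apply Lemma \ref{lemlang} to $\Omega'=Q\cdot\sigma Q$. By Lemma \ref{lemcount} and \eqref{eqdim}, the set $\cL^{-1}(\Omega')x_0$ has pure dimension $\dim X$. Let $Z$ be the closure in $X$ of one of its components through $x_0$, and let $x\in Z$ be general. Then $x\in Px_0$, so it remains to show that $y'=y(Z)$ equals $y$. We have
$$\dist(y',x_0)\leq\dist(y',x)\leq\dist(y,x)=\dist(y,x_0).$$
The second inequality is Lemma \ref{lemnear}. For the first, note that $x_0$ lies in the closure of the orbit of $x$ under the parahoric subgroup at $y'$. The closure order is generated by reflections in walls that separate a vertex from an alcove at $y'$, and such reflections do not increase the distance to $y'$. By uniqueness of the closest point, $y'=y$. The formula for the radius is \eqref{eqcox}.
\end{proof}

For $\lambda=\mu$ the radius is $\depth(G,\mu)$. If $G$ is split and $\mu$ is minuscule, then $J$ acts transitively on the set of components \cite{HV}. This proves Theorem \ref{thmradius}(2).

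\begin{proof}[Proof of Theorem \ref{thmradius}(3)]
We have to show that every $\xi(Z)$ arises as in Proposition \ref{propcox}. Let $y=y(Z)$, let $x\in Z$ be general, and let $Q$ be its stabilizer in $P$. As $\mu$ is minuscule, the vertices $x'$ with $\inv(x,x')=\mu$ form a partial flag variety, on which $Q$ acts through a parabolic subgroup. By the Bruhat decomposition, $y$, $x$ and $\sigma x$ lie in one apartment, and $Q$ has finitely many orbits. Since $x$ is general, Lemma \ref{lemlang} gives $\dim Q\sigma x=\dim Z$. Hence $n=\ell$ in Lemma \ref{lemcount}.

Choose coordinates in which $\xi=x-y$ is dominant and $\xi'=u\sigma_0\xi$, where $u\in W$ is minimal in its double coset for the stabilizers of $\xi$ and $\sigma_0\xi$. The length of $u$ is the number of roots with $\la\alpha,\xi\ra>0>\la\alpha,\xi'\ra$. For such a root $\la\alpha,\xi\ra\notin\Z$, because $\xi'-\xi$ is minuscule. So $u$ has length $\ell$. If $u$ involves no reflection from $\cO$, then $\la\omega_\cO,\xi'-\xi\ra=0$, and $\cO$ is not fractional. Hence $u$ is a product of one simple reflection from each fractional orbit.

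Let $\cO$ be any other orbit, and suppose that all roots in $\cO$ are positive on $\xi$. The positive roots whose support meets $\cO$ are permuted by $u\sigma_0$. They are therefore positive on $\xi$, on $\xi'$, and on the segment in between. This contradicts Lemmas \ref{lemnear} and \ref{lemwall}. So some simple reflection from $\cO$ fixes $\xi$. Let $u'$ be a product of such reflections, one for each non-fractional orbit. Then $\tau=u'u\sigma_0$ is a twisted Coxeter element, and $\lambda=\tau\xi-\xi=u'(\xi'-\xi)$ lies in $W\mu$. The pair $(\xi,\tau\xi)=u'(\xi,\xi')$ again has $n=\ell$, so $\lambda$ is $\tau$-balanced.
\end{proof}

Part (4) can also be extracted from the construction of the components by Xiao and Zhu \cite[Section 4.4]{XZ}. We give a direct argument.

\begin{proof}[Proof of Theorem \ref{thmradius}(4)]
Here $J=G(F)$, and every $y(Z)$ is $J$-conjugate to the origin $o$. The $J_{o,0}$-orbits within a given $J$-orbit of components are thus classified by $\eta=\inv(o,y(Z))$, which can be any dominant coweight. The directions from $y(Z)$ to $o$ and to $x\in Z\cap C$ define parabolic subgroups of $H$, of which the first is rational. By Lemma \ref{lemrat} they contain opposite Borel subgroups for general $x$, as this is an open condition. Then $\inv(o,x)=\eta+\xi(Z)$.

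Fix a dominant $\nu$. We count the $J_{o,0}$-orbits of components whose general point has $\inv(o,x)=\nu$. By the above, we get the number of $J$-orbits of components $Z$ with $\nu-\xi(Z)$ dominant. By Lemma \ref{lemlang}, we also get the number of components of dimension $\la\rho,\mu\ra$ of
$$\{x'\mid\inv(o,x')=\nu,\ \inv(\varpi^\nu o,x')=\mu\}.$$
By the geometric Satake equivalence \cite{Zhu}, this is the multiplicity of $V_\nu$ in $V_\nu\otimes V_\mu$ for the dual group. By the tensor product rule \cite{Li}, it equals the number of $\mathbf b$ of weight zero for which $\nu-\sum_i\varepsilon_i(\mathbf b)\omega_i^\vee$ is dominant. As this holds for all $\nu$, the multisets $\{\xi(Z)\}$ and $\{\sum_i\varepsilon_i(\mathbf b)\omega_i^\vee\}$ agree.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secproof}

Let $y=y(Z)$. Choose a $\sigma$-stable $\breve F$-split maximal torus whose apartment contains a $\sigma$-stable alcove with $y$ in its closure. From now on $\Phi$ is the root system of this torus, with its action of $\sigma$. We obtain a $\sigma$-stable maximal torus and Borel subgroup $T\subseteq B$ of $H$. The simple affine roots not vanishing at $y$ form a single $\sigma$-orbit $R$, and they take a common value $1/m$ at $y$, with $m\in\Z$.

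For $s\in\frac1m\Z$ let $\Phi_s$ be the set of gradients of the affine roots $\psi$ with $\psi(y)=s$. It only depends on $s$ modulo $\Z$, and $\Phi_0$ is the root system of $H$. For $s>0$, the quotient $\fg_s=P_s/P_{s+}$ is a representation of $H$ defined over $\Fq$. It is the sum of the root lines $kE_\alpha$ with $\alpha\in\Phi_s$ and, if $s\in\Z$, of $\ft=\Lie T$. Commutators induce the Lie bracket $\fg_s\times\fg_t\to\fg_{s+t}$, and $J_{y,s}$ maps onto $\fg_s^\sigma$. We refer to \cite{MP} and \cite[Chapter 13]{KP} for these facts.

\subsection{The grading at a very special vertex}

\begin{lemma}\label{lemgrading}
\begin{enumerate}
\item $\Phi_{1/m}$ generates the root lattice.
\item Let $s<s'$ be consecutive elements of $\{s\mid\Phi_s\neq\emptyset\}$. Then there are $\alpha\in\Phi_s$ and $\beta\in\Phi_{s'}$ with $\beta-\alpha\in\Phi\cup\{0\}$.
\item $\sigma$ permutes the irreducible components of $\Phi_0$ transitively. If $s\notin\Z$, any two elements of $\Phi_s$ are linked within $\Phi_s$ by applying $\sigma$ and by adding or subtracting simple roots of $\Phi_0$.
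\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $\sigma$ by a power, we may assume that $\Phi$ is irreducible. If $\sigma$ fixes a special node of the affine Dynkin diagram, then $y$ is hyperspecial, $m=1$, and everything is clear. Otherwise we compare the sizes of $\Phi_0$ for the various $\sigma$-orbits $R$. As $y$ is very special, we are in one of the following cases.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l|l}
\text{diagram}&\text{action of }\sigma&\Phi_0&m\\ \hline
\tilde A_{n-1}&\text{rotation of order }m&(A_{n/m-1})^m&m\\
\tilde A_{2n-1}&\text{reflection without fixed node}&A_{2n-2}&2\\
\tilde B_n&\text{order }2&D_n&2\\
\tilde C_n,\ n\text{ odd}&\text{order }2&A_{n-1}&2\\
\tilde C_n,\ n\text{ even}&\text{order }2&(C_{n/2})^2&2\\
\tilde D_n&\text{order }2\text{, preserving each fork}&D_{n-1}&2\\
\tilde D_n&\text{order }2\text{, exchanging the forks}&A_{n-1}&2\\
\tilde D_n,\ n\text{ even}&\text{order }4&(D_{n/2})^2&2\\
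\tilde D_n,\ n\text{ odd}&\text{order }4&(D_{(n-1)/2})^2&4\\
\tilde E_6&\text{order }3&D_4&3\\
\tilde E_7&\text{order }2&E_6&2
\end{array}$$

Consider a path in the diagram that starts in $R$ and does not return to $R$. The sum of the simple affine roots along it is an affine root with value $1/m$ at $y$. This gives (1).

For (2) it suffices to find $\alpha$ and $\beta$ with positive scalar product. The sum of the elements of $\Phi_s$ is invariant under $\sigma$ and the Weyl group of $H$. So it vanishes, because $y$ is a vertex of $\cB^\sigma$. If $m\leq4$, one of $s,s'$ is congruent to $\pm1/m$. The corresponding set of roots spans the root space and has sum zero, so any root in the other set has positive product with one of its elements. In the first line of the table, the indices $1,\dotsc,n$ fall into blocks of equal size numbered by $\Z/m\Z$. The set $\Phi_{i/m}$ consists of the roots $e_a-e_{a'}$ whose block numbers differ by $i$, and we take two roots with the same $a$.

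The first assertion of (3) is read off from the table. When $\Phi_0=(D_2)^2$, its four nodes are permuted cyclically. For the second assertion, every affine root with value $1/m$ at $y$ arises from an element of $R$ by successively adding simple roots of $\Phi_0$. This settles $s\equiv\pm1/m$. In the first line of the table, $\sigma$ permutes the blocks cyclically, which settles all $s$. The only remaining case is $s\equiv\frac12$ for $\tilde D_n$ with $m=4$. There $\Phi_s$ consists of the $\pm e_a\pm e_{a'}$ with $a$ belonging to the first and $a'$ to the second factor of $\Phi_0$, and these are linked.
\end{proof}

For a subspace $U\subseteq\fg_s$ let $\Psi(U)$ be the set of those $\alpha\in\Phi_s$ for which the $E_\alpha$-coordinate does not vanish identically on $U$. The point of the next lemma is that it only requires stability under the finite group $H(\Fq)$, even for $q=2$.

\begin{lemma}\label{lemallnone}
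Let $s>0$. Assume that for $\alpha\in\Phi_s$ and $\beta\in\Phi_0\setminus\{\pm\alpha\}$, the $\beta$-string through $\alpha$ has at most $p$ elements. This holds under \eqref{star}. Let $U\subseteq\fg_s$ be a $k$-subspace stable under $\sigma$ and $H(\Fq)$, and suppose that $\Psi(U)\neq\Phi_s$. Then $U=0$ if $s\notin\Z$, and $U\subseteq\fz$ if $s\in\Z$.
\end{lemma}
\begin{proof}
The set $\Psi=\Psi(U)$ is $\sigma$-stable. We claim that if two elements of $\Phi_s$ differ by a simple root of $\Phi_0$, then both or neither lie in $\Psi$. Let $M\subseteq H$ be the Levi subgroup given by the $\sigma$-orbit of this simple root. Its root system $\Phi_M$ is a sum of copies of $A_1$ or of $A_2$.

Consider first a class of roots in $\Phi_s\setminus\Phi_M$ that are linked by adding elements of $\Phi_M$. Their root lines span a direct summand $E$ of the $M$-module $\fg_s$. By the assumption on strings, the relevant structure constants are non-zero in $k$. So $E$ is irreducible, and for the same reason its highest weight is $p$-restricted. By Steinberg's restriction theorem \cite{St}, $E$ remains irreducible under $M_{\rm sc}(\Fq)$. The projection of $U$ to $E$ is thus $0$ or $E$, as required.

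It remains to consider two roots in $\Phi_M$, so that $\Phi_M$ is a sum of copies of $A_2$. Let $\alpha_1,\alpha_2$ and $\theta=\alpha_1+\alpha_2$ be the positive roots of one copy. Using $\sigma$ and the longest Weyl group element of $M$, we see that $\Psi$ contains all or none of the $\pm\alpha_i$, and both or neither of $\pm\theta$. Suppose that it contains $-\theta$ but not $-\alpha_2$. Applying a unipotent element of $(B\cap M)(\Fq)$ with non-zero $\alpha_1$-coordinate then produces a non-zero $E_{-\alpha_2}$-coordinate, a contradiction.

Suppose conversely that $-\theta\notin\Psi$. Project an element of $U$ to $\mathfrak{pgl}_3(k)$ and lift it to a matrix $Y$. The group $M_{\rm sc}(\Fq)$ is $\mathrm{SU}_3(q')$ for a power $q'$ of $q$. It acts transitively on the $q'^3+1$ rational isotropic lines of the Hermitian form $h(v,w)=\sum_i v_iw_i^{q'}$. The $E_{-\theta}$-coordinate of $Y$ is $h(Yv,v)$ for a vector $v$ spanning one of these lines. So the form $h(Yv,v)=\sum Y_{ij}v_jv_i^{q'}$ of degree $q'+1$ vanishes at all these points of the Hermitian curve. If $q'\geq3$, it is a multiple of $h(v,v)$ by B\'ezout's theorem. If $q'=2$, the cubics through the nine points are spanned by $h(v,v)$ and $v_1v_2v_3$, and the latter monomial does not occur. In both cases $Y$ is scalar, so $\alpha_1\notin\Psi$. This proves the claim.

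If $s\notin\Z$, Lemma \ref{lemgrading}(3) now gives $\Psi=\emptyset$, so $U=0$. Let $s\in\Z$. Then the positive roots of $\Phi_0$ are all linked, and the longest Weyl group element of $H$ exchanges them with the negative ones. So again $\Psi=\emptyset$, and $U\subseteq\ft$. Let $\alpha$ be a simple root of $\Phi_0$, and let $u\in B(\Fq)$ be unipotent with $\alpha$-coordinate $a\neq0$. For $Y\in U$, the $E_\alpha$-coordinate of $\Ad(u)Y$ is $-a\,d\alpha(Y)$. Thus $d\alpha(Y)=0$ for all $\alpha\in\Phi_0$, which means that $Y\in\fz$.
\end{proof}

\subsection{The generic stabilizer}
Let $N=N(Z)$ be as in Lemma \ref{lemgen}. It is a normal subgroup of $J_{y,0}$. Choose $x_0\in C$ in our apartment such that $\xi=x_0-y$ is dominant for $B$. Then Lemma \ref{lemrat} applies. An affine root $\psi$ with gradient $\alpha$ satisfies
\begin{equation}\label{eqpsi}
\psi(x_0)=\psi(y)+\la\alpha,\xi\ra\in\Z .
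\end{equation}
The minimum of $\la\alpha,\xi\ra$ is $-d$, and a root attaining it lies in $\Phi_{d-1}$.

\medskip\noindent{\it Step 1: $N$ contains the group described in the theorem.}

If $\psi(y)>d-1$, then $\psi(x_0)\geq0$ by \eqref{eqpsi}. For $d<1$ this shows that $C$ is a point, so $N=J_{y,0}$ and the theorem holds. Let $d\geq1$ from now on. Then $P_{(d-1)+}$ fixes $x_0$. So does the bounded part of the torus. Hence so do the preimage of $\mathrm{Cent}(H)$ in $P$ if $d=1$, and the preimage of $\fz$ in $P_{d-1}$ if $d\geq2$ is an integer. All these groups are normal in $P$, so they act trivially on $C$ and on its closure.

\medskip
For $s>0$ let $U_s\subseteq\fg_s$ be the $k$-span of the image of $N\cap P_s$. It is stable under $\sigma$ and $H(\Fq)$, and $[U_s,\fg_t]\subseteq U_{s+t}$ for all $t>0$.

\medskip\noindent{\it Step 2: If $\alpha\in\Phi_s$ and $s+\la\alpha,\xi\ra<0$, then $\alpha\notin\Psi(U_s)$.}

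An element of $P_s$ lies in the big cell, and its torus component is bounded. If it fixes $x_0$, it therefore lies in the big cell of the reductive model attached to $x_0$, and each of its root components fixes $x_0$. By \eqref{eqpsi}, its image in $\fg_s$ then has $E_\alpha$-coordinate zero.

Let $j\in N\cap P_s$ have image $Y\in\fg_s$. For all $g\in P$ with $gx_0\in Z$, the element $g^{-1}jg$ fixes $x_0$. So the $E_\alpha$-coordinate of $\Ad(g)^{-1}Y$ vanishes. This is a closed condition on the image of $g$ in $H$. By Lemma \ref{lemrat} it holds for $g=1$.

\medskip\noindent{\it Step 3: Let $d>1$. Then $U_s=0$ for $0<s<d-1$. Moreover $U_{d-1}=0$ if $d\notin\Z$, and $U_{d-1}\subseteq\fz$ if $d\in\Z$.}

The assertion on $U_{d-1}$ follows from Step 2 and Lemma \ref{lemallnone}. In particular, $\Psi(U_{d-1})=\emptyset$. Suppose that $\Psi(U_s)\neq\emptyset$ for some $s<d-1$, and take $s$ maximal. Then $\Psi(U_s)=\Phi_s$ by Lemma \ref{lemallnone}. Choose $s'\leq d-1$, $\alpha$ and $\beta$ as in Lemma \ref{lemgrading}(2). If $\beta\neq\alpha$, we take the bracket of $U_s$ with $E_{\beta-\alpha}\in\fg_{s'-s}$. The structure constant is non-zero by \eqref{star}. If $\beta=\alpha$, we take the bracket with $\ft\subseteq\fg_{s'-s}$, on which $d\alpha\neq0$ since $G$ is adjoint. In both cases $\beta\in\Psi(U_{s'})$, a contradiction.

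So for $s<d-1$ we have $U_s\subseteq\ft$ and $\Psi(U_{s+1/m})=\emptyset$. Taking the bracket with $\fg_{1/m}$ shows that $d\beta$ vanishes on $U_s$ for all $\beta\in\Phi_{1/m}$. Hence $U_s=0$ by Lemma \ref{lemgrading}(1).

\medskip\noindent{\it Step 4: Let $d>1$. Then $N\subseteq P_{0+}$.}

We have $1/m\leq d-1$, and $\fz=0$ if $m=1$. So $U_{1/m}=0$ by Step 3. Taking commutators with $J_{y,1/m}$, we see that $N$ acts trivially on $\fg_{1/m}$. The kernel of the action of $H(k)$ on $\fg_{1/m}$ is a closed normal subgroup. It meets $T(k)$ trivially by Lemma \ref{lemgrading}(1), so it is trivial. Steps 1, 3 and 4 prove the theorem for $d>1$.

\medskip\noindent{\it Step 5: Let $d=1$. Then the image $\bar N$ of $N$ in $H$ is central.}

Here we argue as in \cite[Section 2.2]{ST}. The parabolic subgroup $\bar Q$ is proper, since some $\alpha\in\Phi_0$ has $\la\alpha,\xi\ra=-1$. By Lemma \ref{lemrat} it contains $\bar N$, and then so does the rational parabolic subgroup $\bigcap_i\sigma^i\bar Q$. The Tits system of $H(\Fq)$ is irreducible by Lemma \ref{lemgrading}(3). So the normal subgroup $\bar N$ lies in $B$ by \cite[IV, \S2.7, Lemma 2]{Bou}. It also lies in the opposite Borel subgroup, and hence in $T$. It therefore commutes with the unipotent elements of $B(\Fq)$, and so it is killed by all simple roots of $H$. This completes the proof of Theorem \ref{thmmain}.\qed

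\section{Oort's conjecture and the Siegel case}\label{secoort}

\begin{proof}[Proof of Corollary \ref{coroort}]
By Theorem \ref{thmmain}, $N(Z)\subseteq J_{y,r}$ for some $r>e/(p-1)$. If $j\in J_{y,r}$, then $\Ad(j)-1$ raises the Moy--Prasad filtration of the Lie algebra by $r$. So all eigenvalues $\zeta$ of $\Ad(j)$ satisfy $v(\zeta-1)\geq r$. The only root of unity with this property is $1$. If $j$ has finite order, it follows that $\Ad(j)=1$ and $j=1$.
\end{proof}

\begin{rem}
Consider a Shimura datum of Hodge type whose group $\mathbf G$ has $\Q$-simple adjoint group, with hyperspecial level at an odd prime $p$. The perfection of its basic locus is $I(\Q)\backslash X_\mu(b)\times\mathbf G(\mathbb A_f^p)/K^p$ for an inner form $I$ of $\mathbf G$, see \cite[Theorem 6.30]{RZ1} and \cite[Corollary 7.2.16]{XZ}. The automorphism groups are the stabilizers in $I(\Q)$, and they are finite. The group $I_{\rm ad}(\Q)$ injects into each simple factor of $I_{\rm ad}(\Q_p)$. So if Corollary \ref{coroort} applies to all components for a single simple factor of $\mathbf G_{{\rm ad},\Q_p}$, then all automorphisms are central on a dense open subset of the basic locus.
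\end{rem}

\begin{ex}
For non-split groups, large depth does not exclude generic torsion. Let $G$ be the adjoint unramified unitary group in an odd number $n$ of variables over $\Q_2$, and let $\mu=\omega_r^\vee$. There are no fractional orbits. Put $\xi=\omega^\vee_{(n-r)/2}$ if $r$ is odd and $\xi=\omega^\vee_{n-r/2}$ if $r$ is even. Then $\sigma_0\xi-\xi\in W\mu$. Each orbit $\cO$ contains a root vanishing on $\sigma_0\xi$, so $\tau\xi=\sigma_0\xi$ for some twisted Coxeter element $\tau$. By Proposition \ref{propcox} there is a component of radius $1$. Its generic stabilizer is $J_{y,0+}$, which contains the involution $\mathrm{diag}(-1,1,\dotsc,1)$.
\end{ex}

Finally let $G=\mathrm{PGSp}_{2g}$ over $\Q_p$ and let $\mu$ be minuscule, so that $d=g/2$ and $m=2$. As in \cite[Section 2]{V}, the stabilizer of a component is the stabilizer of a superspecial Dieudonn\'e lattice $\Lambda_0$. Its endomorphism ring is $\mathrm{Mat}_g(\cO_D)$, where $\cO_D$ is the maximal order in the quaternion division algebra over $\Q_p$. Let $\Pi\in\cO_D$ be a uniformizer.

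\begin{cor}\label{corsiegel}
Let $p$ be odd and $g\geq3$. The automorphism group of a generic principally polarized supersingular $p$-divisible group of dimension $g$ consists of the isometries in $\pm1+\Pi^{g-1}\End(\Lambda_0)$. Its only elements of finite order are $\pm1$.
\end{cor}
\begin{proof}
If $g$ is even, $\Phi_0$ generates a sublattice of index $2$ in the root lattice, so $\fz=0$. Hence $N(Z)=J_{y,(g-1)/2}$ for all $g\geq3$. As $p$ is odd, the map from the isometry group to the adjoint group identifies the Moy--Prasad subgroups of positive depth. By \cite{Le}, the subgroup of depth $i/2$ consists of the isometries in $1+\Pi^i\End(\Lambda_0)$. The last assertion is Corollary \ref{coroort}.
\end{proof}

\begin{prop}\label{propp2}
Let $p=2$ and $g\geq4$. Then $J_{y,(g-1)/2}\subseteq N(Z)\subseteq J_{y,(g-2)/2}$. In particular, $N(Z)$ is torsion free for $g\geq5$.
\end{prop}
\begin{proof}
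Steps 1 and 2 of Section \ref{secproof} do not use \eqref{star}. We have $\la\omega_i,\mu\ra=i/2$, and $\xi$ is $W$-conjugate to $(\tau-1)^{-1}\mu$. By Lemma \ref{lemcox} there are thus a long root $\beta$ with $\la\beta,\xi\ra=-g/2$ and a short root with value $-(g-1)/2$ on $\xi$. Let $t=(g-3)/2$. By Step 2, $\Psi(U_t)\neq\Phi_t$ and $\beta\notin\Psi(U_{t+1/2})$.

If $g$ is even, $\Phi_t=\Phi_{1/2}$ consists of the $\pm e_a\pm e_{a'}$ with $a$ and $a'$ belonging to different factors of $\Phi_0$. If $g$ is odd, we can choose coordinates such that $\Phi_t=\Phi_0$ consists of the $e_a-e_{a'}$. In both cases the strings in Lemma \ref{lemallnone} have at most two elements. So $U_t=0$ for even $g$, and $U_t\subseteq\fz$ for odd $g$. In the latter case $d\beta$ vanishes on $U_t$, because $[U_t,E_\beta]\subseteq U_{t+1/2}$. As $\Phi_0$ and $\beta$ generate the root lattice, we again get $U_t=0$.

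Next, $U_s\neq0$ implies $U_{s+1/2}\neq0$. If $U_s\subseteq\ft$, this follows from Lemma \ref{lemgrading}(1). Otherwise let $\alpha\in\Psi(U_s)$. By the above description, some short root $\gamma\in\Phi_{s+1/2}$ has positive scalar product with $\alpha$. Since $\gamma$ is short, $[E_\alpha,E_{\gamma-\alpha}]=\pm E_\gamma$, and so $\gamma\in\Psi(U_{s+1/2})$.

Thus $U_s=0$ for $0<s\leq t$. In particular $U_{1/2}=0$, so the argument of Step 4 applies and gives $N(Z)\subseteq J_{y,t+1/2}$. For $g\geq5$ we have $t+\frac12>1$, and this group is torsion free by the proof of Corollary \ref{coroort}.
\end{proof}

By uniformization, Corollary \ref{corsiegel} and Proposition \ref{propp2} give a new proof of \cite[Theorem 1.1]{V} for all $g\geq3$.

\end{document}
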